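\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\Chow}{\mathrm{Chow}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\vp}{\varphi}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\numberwithin{equation}{section}

\begin{document}
\title{Chow stability at a fixed level and moduli of cscK manifolds}
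\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that a polarized manifold with a constant scalar curvature K\"ahler metric and finite automorphism group is Chow stable at every level above a bound that depends only on its Hilbert polynomial. For an arbitrary automorphism group it is Chow polystable above such a bound whenever the Futaki-Mabuchi obstruction vanishes. For K-polystable Fano manifolds the bound depends only on the dimension. For finite automorphism groups we also prove that the existence of such a metric is a Zariski open condition, and that these manifolds have quasi-projective moduli spaces given by geometric invariant theory.
\end{abstract}
\maketitle

\section{Introduction}
Mumford \cite{Mu} proposed to construct moduli spaces of polarized manifolds $(M,L)$ by embedding them with the sections of $mL$ and taking a GIT quotient of their Chow points. This requires a single level $m$ at which all the manifolds in question are stable. He found such a level for curves, and Gieseker \cite{Gi} did so for surfaces of general type.

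In higher dimensions the main route to Chow stability goes through differential geometry. By a theorem of S. Zhang \cite{Zh}, Chow polystability is equivalent to the existence of a balanced embedding. Donaldson \cite{D1} produced balanced embeddings for all large $m$ when $c_1(L)$ contains a K\"ahler metric of constant scalar curvature (a \emph{cscK metric}) and $\Aut(M,L)$ is finite. If $\Aut(M,L)$ is infinite there is an obstruction, found by Futaki \cite{Fu} and Mabuchi \cite{Ma1}, and Mabuchi \cite{Ma2} showed that for large $m$ it is the only one.

For Fano manifolds, Tosatti \cite{To} proved that a K\"ahler-Ricci flow with bounded curvature converges to a K\"ahler-Einstein metric if the manifold is both K-polystable and asymptotically Chow semistable. He expected the first condition to imply the second. K-polystability alone is now known to give the metric \cite{CDS}, \cite{Ti} and the convergence of the flow \cite{CSW}. So the expected implication holds precisely when the Futaki-Mabuchi obstruction vanishes, which is not always the case \cite{OSY}.

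These results on Chow stability rest on the asymptotic expansion of the Bergman kernel, whose error terms depend on the curvature of the metric. In \cite{To} it is the curvature assumption that makes the expansion uniform. In an algebraic family no such bound is available, since the manifolds can degenerate, and the level furnished by Donaldson's proof may go to infinity. Thus it does not give the single level that Mumford's construction needs. We prove that such a level exists (see section 2 for the definitions).

\begin{thm}\label{main}
For every polynomial $P$ there is an integer $m_0=m_0(P)$ with the following property. Let $(M,L)$ be a polarized manifold with Hilbert polynomial $P$ which has a cscK metric in $c_1(L)$, and let $m\geq m_0$. Then $(M,mL)$ is Chow polystable if and only if the Futaki-Mabuchi obstruction vanishes at level $m$. If $\Aut(M,L)$ is finite, then $(M,mL)$ is Chow stable.
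\end{thm}

\begin{cor}\label{cor}
(a) There is an integer $m(n)$ such that for every K-polystable Fano manifold $M$ of dimension $n$ and every $m\geq m(n)$, the pair $(M,-mK_M)$ is Chow polystable if and only if the Futaki-Mabuchi obstruction vanishes at level $m$. If $M$ is K-stable, the pair is Chow stable.

(b) Canonically polarized manifolds, and polarized manifolds with $c_1(M)=0$, are Chow stable at all levels $m\geq m_0(P)$, where $P$ is the Hilbert polynomial.
\end{cor}

The same proof gives the moduli space.

\begin{thm}\label{moduli}
(a) In a smooth family of polarized manifolds over a complex scheme of finite type, the fibers that have a cscK metric and finite automorphism group form a Zariski open set.

(b) Fix $P$ and a sufficiently large $m$. The polarized manifolds with Hilbert polynomial $P$, a cscK metric and finite automorphism group, embedded by bases of $H^0(M,mL)$, form an open subscheme of the Hilbert scheme of $\PP^{P(m)-1}$. This subscheme has a geometric quotient by $SL(P(m),\C)$, and the quotient is quasi-projective.
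\end{thm}

The points of the quotient are the isomorphism classes of the pairs $(M,mL)$. Moduli of cscK manifolds were constructed as complex analytic spaces by Fujiki-Schumacher \cite{FS} and Dervan-Naumann \cite{DN}. For Fano manifolds, Zariski openness is due to Donaldson \cite{D2} and Odaka \cite{Od} (see also \cite{BL}) and quasi-projectivity to Li-Wang-Xu \cite{LWX}. Viehweg \cite{Vi} proved quasi-projectivity when $K_M$ is semiample. These proofs do not show that the Chow points are stable. For general polarizations, Dervan \cite{De} showed that in an irreducible family the set in (a), if nonempty, contains the complement of countably many proper subvarieties. As far as we know, Theorem \ref{main} is new even for canonically polarized manifolds of dimension at least three.

Some comments on the hypotheses are in order. Smoothness cannot be dropped, because singular K\"ahler-Einstein varieties can be asymptotically Chow unstable \cite{WX}, \cite{OSS}. So Theorem \ref{main} holds even though the natural limits of the manifolds in it may be unstable at all large levels. Some stability condition is needed in Theorem \ref{moduli}, since moduli spaces of polarized manifolds need not be quasi-projective \cite{Ko}. The bound $m_0$ comes from a compactness argument and is not effective. We use two recent results on the Yau-Tian-Donaldson conjecture, both stated in section 2. A theorem of Boucksom-Jonsson \cite{BJ3} is used for both theorems, and one of Trusiani \cite{Tr} only for Theorem \ref{moduli}.

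The strategy is to compare the Chow weight with the Mabuchi energy, as is done in \cite{To} for the corresponding functionals. We make the comparison algebraically, with the Frobenius map in place of the Bergman kernel, so that the constants do not see the curvature. There are two estimates. The first bounds the Chow weight from below, with the sharp constant, by the part of the non-Archimedean Mabuchi energy that is visible on a fixed model of $M\times\PP^1$. The second says that a filtration with small Chow weight is close to one of bounded level, obtained from its multiplier ideals. If Theorem \ref{main} failed, the second estimate would let us pass to a limit of destabilizing filtrations on varying manifolds. The limit lives on a manifold which is again cscK, and by the first estimate it violates the theorem of Boucksom-Jonsson.

Several ideas come from elsewhere. Both estimates start from the Hilbert-Kunz proof of Lech's inequality (see \cite{WY}), and the second was suggested by the F-signature of pairs \cite{BST}. The resolutions that control Frobenius pullbacks are Arapura's \cite{Ar}. Approximation by multiplier ideals is Demailly's method, in the form used in \cite{BBJ}, and our compactness statement is modeled on the compactness under an entropy bound in \cite{BBEGZ}. Limits over an ultrapower of $\C$ were used by de Fernex-Musta\c{t}\u{a} \cite{dFM}, and generic limits of filtrations by Blum-Jonsson \cite{BlJ}.

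Section 2 fixes the notation and collects the results that we quote. Section 3 contains the two estimates, and section 4 the proofs of the theorems.

\section{Notation and Basic Results}
In this section we express Chow stability in terms of filtrations and state what we need about cscK manifolds.\\

Throughout, $M$ is a connected projective manifold of dimension $n\geq 1$ and $L$ is an ample line bundle. We write line bundles additively and omit pullbacks. We put
$$d=n+1,\qquad V=L^n,\qquad \overline{S}=-nV^{-1}K_M\cdot L^{n-1},\qquad R_m=H^0(M,mL).$$
By Riemann-Roch the dimension of $R_m$ is
\begin{equation}\label{rr}
N_m=\frac{Vm^n}{n!}\Big(1+\frac{\overline{S}}{2m}+O(m^{-2})\Big).
\end{equation}
The automorphisms of $M$ that preserve the isomorphism class of $L$ form a linear algebraic group $\Aut(M,L)$.

Suppose that $mL$ is very ample. A basis $s_j$ of $R_m$ and rational weights $\lambda_j$ determine a \emph{filtration} $W$ of level $m$, with $W_\lambda$ the span of the $s_j$ such that $\lambda_j\leq\lambda$. Its \emph{potential} is the function
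$$\vp_W(v)=-\frac1m\min_j\,(v(s_j)+\lambda_j)$$
on the real valuations of $\C(M)$ that are trivial on $\C$. We call $W$ \emph{normalized} if the weights are integers and the smallest one is $0$. In this case the sections $t^{\lambda_j}s_j$ generate an ideal $\I$ on $M\times\mathbb{A}^1$, the \emph{flag ideal} of $W$, which we extend trivially to $M\times\PP^1$. On a modification where $\I$ becomes $\OO(-G)$, the class $L_\vp=L-G/m$, with $\vp=\vp_W$, is nef over $\PP^1$. We have $\vp\leq\psi$ exactly when $L_\psi-L_\vp$ is effective on a common normal modification. The energy is
$$E(\vp)=\frac{L_\vp^{d}}{dV}\leq 0.$$

For large $k$, products of $k$ of the $s_j$ induce a filtration of $R_{km}$, and $-E(\vp_W)$ is the limit as $k\to\infty$ of its average weight divided by $km$ (see \cite{Mu}, \cite{BHJ}). This formula defines $E(\vp_W)$ for all rational weights. It is nonincreasing and positively homogeneous in the weights, and it drops by $c/m$ when $c$ is added to all of them. We set
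$$\Chow(W)=\frac{\sum_j\lambda_j}{mN_m}+E(\vp_W),\qquad \|W\|=\frac{\sum_j(\lambda_j-\min_l\lambda_l)}{mN_m}.$$
If the $\lambda_j$ are the weights of a one-parameter subgroup of $SL(R_m)$, then $\Chow(W)$ is a positive multiple of the Hilbert-Mumford weight of the Chow form of $M$ \cite[Theorem 2.9]{Mu}. So $(M,mL)$ is Chow stable if and only if $\Chow(W)>0$ whenever $\|W\|>0$. It is called Chow polystable if the $SL(R_m)$-orbit of the Chow form is closed.

Let $T\subset\Aut(M,L)$ be a torus, with a lift of its action to $L$. A $T$-invariant filtration has a basis of eigenvectors $s_j$, with characters $\alpha_j$. Put
$$\overline\alpha_m=\frac{1}{mN_m}\sum_j\alpha_j,\qquad \overline\alpha=\lim_{m\to\infty}\overline\alpha_m.$$
For a rational cocharacter $\xi$, the \emph{twist} $W^\xi$ has weights $\lambda_j+\langle\alpha_j,\xi\rangle$, and
\begin{equation}\label{twist}
\Chow(W^\xi)=\Chow(W)+\langle\overline\alpha_m-\overline\alpha,\xi\rangle.
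\end{equation}
We say that the \emph{Futaki-Mabuchi obstruction vanishes at level $m$} if $\overline\alpha_m=\overline\alpha$ for a maximal torus. Twisting the trivial filtration shows that this is necessary for Chow semistability.

We call a $T$-invariant filtration \emph{reduced} if $\|W\|\leq\|W^\xi\|$ for all $\xi$. Every $T$-invariant filtration has a reduced twist, since $\|W^\xi\|$ is a nonnegative rational piecewise linear function of $\xi$. Let $c_\xi$ be the minimum of $\xi$ on the moment polytope. Let $v_\xi$ be the $T$-invariant valuation with $v_\xi(s)=\langle\alpha,\xi\rangle-mc_\xi$ for every eigenvector $s\in R_m$ of character $\alpha$. If the smallest weight of $W$ is $0$, then $W$ is reduced exactly when
\begin{equation}\label{red}
\vp_W(v_\xi)+\langle\overline\alpha_m,\xi\rangle-c_\xi\geq 0\quad\text{for all }\xi.
\end{equation}
A reader interested only in finite automorphism groups can take $T$ trivial, in which case every filtration is reduced.

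A \emph{model} is a smooth projective variety $\Y$ with a $\C^*$-equivariant morphism to $M\times\PP^1$ which is an isomorphism away from $t=0$, and whose central fiber $\Y_0$ has simple normal crossing support. We write $\Y^\circ$ for the part over $\mathbb{A}^1$ and $F$ for the fiber at infinity. A divisor is \emph{vertical} if it lies over $t=0$. We define
$$\M_\Y(\vp)=\frac1V K_{\Y/\PP^1}\cdot L_\vp^n+\overline{S}E(\vp).$$
The limit of a decreasing sequence of potentials with bounded energy belongs to the space $\E^1$ of \cite{BJ1}. The functionals $E$ and $\M_\Y$ extend to $\E^1$ and are continuous along such sequences. The non-Archimedean Mabuchi energy $\M$ is the supremum over all models of the same expression, with $K_{\Y/\PP^1}$ replaced by the smaller divisor $K_{\Y/\PP^1}+\Y_{0,\mathrm{red}}-\Y_0$ (see \cite{BJ2}). In particular
\begin{equation}\label{sup}
\M(\vp)\leq\sup_\Y\M_\Y(\vp).
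\end{equation}
The reduced $J$-functional of \cite{Hi}, \cite{Li} is the infimum of $J=\sup-E$ over the twists of a $T$-invariant potential. In our notation it is
$$J_T(\vp)=\inf_\xi\big(\vp(v_\xi)+\langle\overline\alpha,\xi\rangle-c_\xi\big)-E(\vp).$$

\begin{thm}[Boucksom-Jonsson \cite{BJ3}, see also \cite{BJ4}]\label{bj}
If $c_1(L)$ contains a cscK metric and $T$ is a maximal torus of $\Aut(M,L)$, then there is $\sigma>0$ such that $\M(\vp)\geq\sigma J_T(\vp)$ for all $T$-invariant $\vp\in\E^1$.
\end{thm}

\begin{thm}[Trusiani \cite{Tr}]\label{tr}
Suppose that $\Aut(M,L)$ is finite and that $(M,L)$ is uniformly K-stable, meaning that for some $\sigma>0$ the Donaldson-Futaki invariant of every normal ample test configuration is at least $\sigma J$. Then $c_1(L)$ contains a cscK metric.
\end{thm}

\begin{thm}[\cite{FS}, \cite{RST}]\label{open}
Let a torus $T$ act fiberwise on a smooth family of polarized manifolds. If one fiber is cscK and has $T$ as a maximal torus of automorphisms, then the same is true for all fibers that are close to it in the classical topology.
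\end{thm}
When $T$ is nontrivial the implicit function theorem in \cite{RST} gives extremal metrics. The torus remains maximal by semicontinuity of the dimension of its centralizer, and the metrics are cscK because the Futaki invariant of $T$ is locally constant.

We now specify what our constants depend on. On a model $\Y$ we fix a very ample divisor $A=rL+U$, where $U$ is effective and vertical, and where $kL$ is very ample without higher cohomology for all $k\geq r$. On the \emph{trivial model} $M\times\PP^1$ we take $U=\Y_0$, so that $A\cong rL$ on $\Y^\circ$. We also fix an integer $\rho\geq1$ such that:
\begin{itemize}
\item $\rho A\pm K_\Y$ are globally generated;
\item $\OO_\Y$ is $\rho$-regular with respect to $A$, in the sense of Castelnuovo-Mumford;
\item $kL$ is $\rho$-regular on $\Y^\circ$ for $0\leq k<r$.
\end{itemize}
A constant is \emph{uniform} if it depends only on $r$, $\rho$, $h^0(A)$, the Hilbert polynomial of $(M,L)$, and the intersection numbers of $L$, $A$ and the Chern classes of $\Y$. These data are unchanged when we spread $\Y$ out over a finitely generated ring and pass to a general fiber, of any characteristic.

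\begin{lemma}\label{hodge}
Let $\vp\leq\psi$ be potentials of normalized filtrations, with $E(\vp)\geq-\Theta$ and $\Theta\geq1$. Then for a uniform constant $C$ we have
$$|\M_\Y(\psi)-\M_\Y(\vp)|\leq C\,\Theta^{1/2}\,(E(\psi)-E(\vp))^{1/2}.$$
\end{lemma}
\begin{proof}
The divisors $Z=L_\psi-L_\vp$ and $Z'=A/r-L_\psi$ are effective and vertical. So every product of $d$ factors taken from the relatively nef classes $L_\vp$, $L_\psi$, $A/r$ lies between $L_\vp^d$ and $(A/r)^d$. Put $\delta=L_\psi^d-L_\vp^d\leq C\Theta$ and $\Omega=L_\vp^lL_\psi^{n-1-l}$, where $0\leq l<n$. The numbers $ZL_\vp\Omega$ and $ZL_\psi\Omega$ are among the nonnegative terms of the telescoping sum for $\delta$. Hence $-Z^2\Omega\leq\delta$, while $-Z'^2\Omega\leq C\Theta$. The pairing defined by $\Omega$ is negative semidefinite on vertical divisors, so
$$Z\cdot(A/r)\cdot\Omega=ZL_\psi\Omega+ZZ'\Omega\leq\delta+(C\Theta\delta)^{1/2}.$$
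Finally $|K_{\Y/\PP^1}Z\Omega|\leq\rho AZ\Omega$, and we sum over $l$.
\end{proof}

\section{Chow Weights and the Frobenius Map}
In this section we prove the two estimates for the Chow weight. Neither of them assumes any stability.\\

Fix a normalized filtration $W$ of level $m$, with flag ideal $\I$ and potential $\vp$. We write
$$D=mL_\vp=mL-G,\qquad w=\sum_j\lambda_j,\qquad e=-\frac{D^d}{d!}=-\frac{Vm^d}{n!}E(\vp).$$
The class $D+\Lambda F$ is nef for $\Lambda\geq\max\lambda_j$.

We will prove inequalities among finitely many intersection numbers and ranks of linear maps. To do so we may define all the data over a finitely generated subring of $\C$, reduce at a general closed point, and work over $\overline{\mathbb{F}}_p$. The prime $p$ depends on $W$, but uniform constants do not.

For a power $q$ of $p$, let $\Phi_q$ be the corresponding iterate of the Frobenius map of $\Y$. Since $\Y$ is smooth, $\F_q=\Phi_{q*}\OO_\Y$ is locally free of rank $q^d$. For a coherent sheaf $\mathcal{G}$ we have $\mathcal{G}\otimes\F_q=\Phi_{q*}\Phi_q^*\mathcal{G}$. For an ideal $\bb$ we have $\Phi_q^*(\OO/\bb)=\OO/\bb^{[q]}$, where $\bb^{[q]}\subset\bb^q$ is generated by the $q$th powers of the elements of $\bb$. The ground field is perfect, so Frobenius twists do not affect dimensions.

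Let $\N$ be a quotient of $\OO_\Y^{\oplus s}$ supported on the central fiber. For a vector bundle $\V$ we put
$$c_\N(\V)=\mathrm{rank}\big(H^0(\Y^\circ,\V)^{\oplus s}\to H^0(\N\otimes\V)\big),$$
and we write $c_\bb$ when $\N=\OO/\bb$. For a line bundle $Q$ we then have
\begin{equation}\label{frob}
c_\bb(\F_q(Q))=c_{\bb^{[q]}}(qQ)\geq c_{\bb^q}(qQ).
\end{equation}

\begin{lemma}\label{basic}
Let $a=d+1+\rho$ and $\nu=h^0(A)$.

(i) For all large $q$ and every finite set of points of the scheme $\Y$, there is a map $\F_q(-aA)\to\OO^{\oplus q^d}$ which is an isomorphism at these points. For every $\N$ and every line bundle $Q$ we have
$$c_\N(\F_q(Q))\leq q^dc_\N(Q+aA).$$

(ii) If $0\leq k<r$ and $j\geq\rho$, then for every $\N$
$$c_\N(kL+(j+1)A)\leq\frac{j-\rho+\nu}{j-\rho+1}\,c_\N(kL+jA).$$
\end{lemma}
\begin{proof}
By duality $\F_q^\vee=(\Phi_{q*}K_\Y)(-K_\Y)$, and by Serre vanishing $\Phi_{q*}K_\Y$ is $(d+1)$-regular for large $q$. So $\F_q^\vee(aA)$ is globally generated, and $q^d$ general sections give the map. If it is an isomorphism at the associated points of $\N$, it remains injective after tensoring with $\N$. This proves (i).

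The images whose dimensions appear in (ii) form a graded module over a polynomial ring in $\nu$ variables. By regularity it is generated in degree $\rho$. Write it as a quotient of a free module and pass to the initial submodule. It is then enough to show that the number $h(l)$ of monomials of degree $l$ outside a monomial ideal satisfies $(l+1)h(l+1)\leq(l+\nu)h(l)$. For this, count the pairs $(x^\gamma,x_ix^\gamma)$ of such monomials with $|\gamma|=l$, each with multiplicity $\gamma_i+1$. A monomial of degree $l+1$ is counted $l+1$ times, and one of degree $l$ at most $l+\nu$ times.
\end{proof}

The first estimate comes from the fact that $q^{-d}c_1(\F_q)$ converges to $K_\Y/2$.

\begin{prop}\label{sharp}
For every model $\Y$ there is a uniform constant $C$ such that every normalized filtration $W$ of level $m\geq C$ satisfies
$$2m\,\Chow(W)\geq\M_\Y(\vp_W)-\frac Cm\,(1-E(\vp_W)).$$
\end{prop}
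\begin{proof}
In this proof $O(m^k)$ denotes a quantity bounded by $Cm^k(1-E(\vp))$, with $C$ uniform. Let $j=\lfloor m/r\rfloor$ and
$$H=mL+jU=(m-jr)L+jA,\qquad \bb=\I\cdot\OO_\Y(-jU).$$
Then $H\otimes\bb$ is generated by its sections on $\Y^\circ$. On the blow-up $\X$ of $\bb$ the divisor $Z=H-D$ is effective and vertical, and $\bb\OO_\X=\OO(-Z)$.

Let $\gamma$ be a monomial of degree $i$ in $A$ and the Chern classes of $\Y$. We claim that
\begin{equation}\label{chern}
\gamma\cdot(H^{d-i}-D^{d-i})=O(m^{d-i}).
\end{equation}
The class $H^{d-i}-D^{d-i}=\sum_lZH^lD^{n-i-l}$ is effective. The bundle $\Omega^1_\Y(2A)$ is globally generated, so on effective cycles its Chern monomials lie between $0$ and the corresponding power of its first Chern class \cite[Corollary 2.6]{DPS}. This reduces \eqref{chern} to the case $\gamma=A^i$. Since $H-jA$ is nef, in that case the left side is between $0$ and $j^{-i}(H^d-D^d)$, which proves the claim.

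We now pass to characteristic $p$. By \cite{Br} the sheaves $\OO/\bb^k$, $k\geq1$, have only finitely many associated points altogether. Fix a large $q$, put $\E=\F_q(-aA)$, and choose $\iota:\E\to\OO^{\oplus q^d}$ which is an isomorphism at these points. We get an exact sequence
$$0\to\E/\bb\E\to(\OO/\bb)^{\oplus q^d}\to\N\to0,$$
which defines $\N$, and therefore
\begin{equation}\label{split}
q^dc_\bb(H)\geq c_\bb(\E(H))+c_\N(H).
\end{equation}
We estimate the two terms on the right separately.

For the first term put $H'=H-aA$, which is ample, and $D'=D-aA$. Using \eqref{frob} and the sections with a pole of order at most $q\Lambda$ along $F$, we get for every positive integer $\Lambda$
$$\liminf_{q\to\infty}\frac{d!}{q^d}\,c_\bb(\E(H))\geq(H'+\Lambda F)^d-\vol(D'+\Lambda F).$$
Let $u=1-ar/m$ and $D_\Lambda=D+u^{-1}\Lambda F$. Then $D'+\Lambda F=uD_\Lambda+Z'$, where $Z'=(1-u)D-aA$ is vertical. For a big class $B$ and a nef class $B'$ we have the Khovanskii-Teissier inequality $\vol(B)(B'^d)^{n}\leq(B\cdot B'^n)^d$. It follows from the log-concavity of the volume, which holds in any characteristic \cite{LM}. Applied with $B'=D_\Lambda$ it gives, as $\Lambda\to\infty$,
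$$\vol(D'+\Lambda F)\leq D_\Lambda^d\Big(u+\frac{Z'D^n}{D_\Lambda^d}\Big)^d=u^dD_\Lambda^d+du^nZ'D^n+o(1).$$
The terms linear in $\Lambda$ in $(H'+\Lambda F)^d$ and in $u^dD_\Lambda^d$ both equal $d\Lambda(um)^nV$, so they cancel. We are left with the lower bound $H'^d-u^dD^d-du^nZ'D^n$. Now $u^d+du^n(1-u)$ differs from $1$ by at most $Cm^{-2}$. Together with \eqref{chern} this gives
\begin{equation}\label{first}
\liminf_{q\to\infty}\frac{c_\bb(\E(H))}{q^d}\geq\frac{H^d-D^d}{d!}-\frac{aA\cdot(H^n-D^n)}{n!}+O(m^{n-1}).
\end{equation}

For the second term we apply the Frobenius map once more, with a power $q'$ that goes to infinity while $q$ is fixed. Put $b=a+d+2+d\rho$ and $Q=H+bA$. By Lemma \ref{basic},
\begin{equation}\label{again}
(1+C/m)\,c_\N(H)\geq c_\N(Q+aA)\geq q'^{-d}c_\N(\F_{q'}(Q)).
\end{equation}
By Serre vanishing $\F_q$ is $(d+1)$-regular. So it has a left resolution whose $l$th term is a sum of copies of $-(d+1+l\rho)A$, see \cite[Corollary 3.2]{Ar}. In the resulting resolution of $\E(Q)$, the terms with $l\leq d$ are sums of line bundles $H+b'A$ with $b'\geq1$. The resolution is locally split, so it stays exact after applying $\Phi_{q'}^*$ and tensoring with $\bb^{q'}$. Moreover $H+b'A$ on $\Y$ and $D+b'A$ on $\X$ are ample over $\PP^1$, and for large $q'$ the derived direct image of $\OO_\X(-q'Z)$ is $\bb^{q'}$.

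By Serre vanishing it follows that, for $\V=\OO$ or $\V=\E$ and for large $q'$, the sheaves $\Phi_{q'}^*(\V(Q))$ and $\Phi_{q'}^*(\V(Q))\otimes\bb^{q'}$ have no higher cohomology on $\Y^\circ$. So their quotient has no higher cohomology, and all its sections lift to $\Y^\circ$. Since $\Phi_{q'}^*$ multiplies $\mathrm{ch}_i$ by $q'^i$, Riemann-Roch on $\Y$ and $\X$ shows that the space of these sections has dimension
$$q'^d\int_\X\mathrm{ch}(\V)\exp(bA)\,(\exp H-\exp D)+o(q'^d).$$
The sheaf $\Phi_{q'}^*\N$ surjects onto the cokernel of $\Phi_{q'}^*\iota$ modulo $\bb^{q'}$, and by the choice of $\iota$ the map $\Phi_{q'}^*\iota$ is injective modulo $\bb^{q'}$. So $c_\N(\F_{q'}(Q))$ is at least $q^d$ times the dimension above for $\V=\OO$, minus the one for $\V=\E$. Letting $q'\to\infty$ in \eqref{again} we obtain
$$(1+C/m)\,\frac{c_\N(H)}{q^d}\geq\int_\X\big(1-q^{-d}\mathrm{ch}(\E)\big)\exp(bA)\,(\exp H-\exp D).$$
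Grothendieck-Riemann-Roch for $\Phi_q$ says that $\mathrm{ch}(\F_q)\mathrm{Td}(\Y)=\sum_iq^{d-i}\mathrm{Td}_i(\Y)$. So as $q\to\infty$ the first factor in the integral converges to
$$1-\mathrm{Td}(\Y)^{-1}\exp(-aA)=aA-\tfrac12K_\Y+(\text{terms of degree}\geq2).$$
By \eqref{chern} we conclude that
\begin{equation}\label{second}
\liminf_{q\to\infty}\frac{c_\N(H)}{q^d}\geq\frac{(aA-\frac12K_\Y)\cdot(H^n-D^n)}{n!}+O(m^{n-1}).
\end{equation}

Combining \eqref{split}, \eqref{first} and \eqref{second}, we get
$$c_\bb(H)\geq\frac{H^d-D^d}{d!}-\frac{K_\Y\cdot(H^n-D^n)}{2\,n!}+O(m^{n-1}).$$
On the other hand $R_m[t]$ has codimension $\chi(\Y,H)-N_m$ in $H^0(\Y^\circ,H)$, because $mL$ and $H$ have no higher cohomology on $\Y^\circ$. The subspace $\bigoplus_\lambda t^\lambda W_\lambda$ has codimension $w$ in $R_m[t]$ and consists of sections of $H\otimes\bb$. So
$$c_\bb(H)\leq w+\chi(\Y,H)-N_m=w+\frac{H^d}{d!}-\frac{K_\Y\cdot H^n}{2\,n!}-\frac{Vm^n}{n!}+O(m^{n-1}).$$
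Since $K_{\Y/\PP^1}=K_\Y+2F$ and $F\cdot D^n=Vm^n$, the last two inequalities give
$$w\geq e+\frac{K_{\Y/\PP^1}\cdot D^n}{2\,n!}+O(m^{n-1}).$$
Dividing by $mN_m$ and using \eqref{rr} and \eqref{chern} proves the proposition.
\end{proof}

The second estimate compares $e$ with the colength of a power of a multiplier ideal of $\I$. We will apply it when $\Delta$ has order $m^n$ and $\ell$ is a small multiple of $m$.

\begin{prop}\label{gap}
There is a constant $C$, uniform for the trivial model, such that every normalized filtration of level $m\geq C$ satisfies
$$\Delta:=(1+C/m)\,w-e\geq0.$$
Moreover, let $0<\kappa<1/4$, let $3\leq\ell\leq m/C$ be an integer, and let $c\geq 2d/(\kappa\ell)$ be rational. Put $\J=\J(\I^c)$. Then for all integers $j\geq 1/(c(1-4\kappa))$ and $k\geq m$ we have
$$\Big(1-\frac2\ell\Big)^de\leq\dim\frac{R_k[t]}{H^0(M\times\mathbb{A}^1,kL\otimes\J^j)}+4\kappa w+(\ell+1)N_m+\frac{d!\,\ell}{\kappa^d}\Delta.$$
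\end{prop}
\begin{proof}
\emph{Step 1. Colengths.} Let $Y=M\times\mathbb{A}^1$. Choose a model $\X$ on which $\I$ is invertible, and let $\Sigma$ be its reduced central fiber. Let $\mathcal{S}$ be the finite set of valuations $v=\ord_{\Sigma'}/\ord_{\Sigma'}(t)$, where $\Sigma'$ runs over the components of $\Sigma$. Put $g(v)=v(\I)$. For a function $h:\mathcal{S}\to\mathbb{R}$ let $w_k(h)$ be the codimension of
$$R_k(h)=\{s\in R_k[t]: v(s)\geq h(v)\text{ for all }v\in\mathcal{S}\}.$$
It is nondecreasing in $h$, and $w_m(g)\leq w$. Multiplying by a general section of $(k'-k)L$ shows that $w_k(h)\leq w_{k'}(h)$ if $k'\geq k+r$. Asymptotic Riemann-Roch for the nef classes $mL+\Lambda F$ and $D+\Lambda F$ gives
\begin{equation}\label{asym}
w_{lm}(lg)\geq l^de-o(l^d)\quad\text{as }l\to\infty.
\end{equation}
All of this remains true in characteristic $p$.

The valuations in $\mathcal{S}$ are $\C^*$-invariant. So $w_k(h)$ is the sum over the integers $\lambda\geq0$ of the codimension of
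$$\{s\in R_k: v(s)+\lambda\geq h(v)\text{ for all }v\in\mathcal{S}\}.$$
Let $\overline w_k(h)$ be the integral of this codimension over the real $\lambda\geq0$. Then $\overline w_k\leq w_k\leq\overline w_k+N_k$. We claim that $\overline w_k$ is convex in $h$. For each $v$ choose a basis $\{\eta_{v,i}\}$ of $R_k^*$ and numbers $a_{v,i}$ with $v(s)=\min\{a_{v,i}:\eta_{v,i}(s)\neq0\}$. Give $\eta_{v,i}$ the weight $\max(h(v)-a_{v,i},0)$. The codimension above is the rank of the set of functionals of weight greater than $\lambda$. So by the greedy algorithm $\overline w_k(h)$ is the largest total weight of a basis of $R_k^*$ chosen among the $\eta_{v,i}$. This is a maximum of convex functions of $h$.

\emph{Step 2. A regularization of $g$.} Take general sections $y_0,\dots,y_n$ of $rL$. The functions $x_i=y_i/y_0$, $1\leq i\leq n$, and $x_d=t$ are \'etale coordinates at the center on $Y$ of every $v\in\mathcal{S}$. Let $\OO_v$ be the local ring of $Y$ at this center, and let $\tau:\OO_v\to\OO_v[[z_1,\dots,z_d]]$ be the Taylor expansion, so that $\tau(x_i)=x_i+z_i$. If $g(v)>0$ we put $\theta=2g(v)/\ell$ and
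$$v_\theta\Big(\sum h_\alpha z^\alpha\Big)=\min_\alpha\,(v(h_\alpha)+\theta|\alpha|).$$
By Gauss's lemma this is a valuation. So $v'=v_\theta\circ\tau$ is a valuation of $\OO_v$, and $v'\leq v$. We define
$$\tilde g(v)=v'(\I)+3\kappa g(v)\leq 2g(v),$$
and we let $\tilde g(v)=0$ if $g(v)=0$. We claim that
\begin{equation}\label{mult}
\tilde g(v)\leq(1-4\kappa)\,j\,v(\J)+4\kappa g(v).
\end{equation}

To see this, identify $z_i$ with the difference of the coordinates $x_i$ on the two factors of $Y\times Y$. Then $v_\theta$ is a valuation on $Y\times Y$ which restricts to $v$ and $v'$ on the factors. On $\X\times Y$ it is monomial in an equation of $\Sigma'$ and the $z_i$. So its log discrepancy over $Y\times Y$ equals $v(K_{\X/Y}+\Sigma)+d\theta$. The pair $(\X\times\X,\Sigma\times\X+\X\times\Sigma)$ is log canonical, so the same log discrepancy is at least $v(K_{\X/Y}+\Sigma)+v'(K_{\X/Y}+\Sigma)$. Hence $v'(K_{\X/Y}+\Sigma)\leq d\theta$. On $\X$, the divisor of an element of $\J$ is at least $cG-\Sigma-K_{\X/Y}$. Therefore
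$$v(\J)\geq v'(\J)\geq cv'(\I)-d\theta\geq c\,(v'(\I)-\kappa g(v)),$$
which gives \eqref{mult}.

Let $f\in R_m[t]$ be a general linear combination of the generators $t^{\lambda_i}s_i$. Then $v(f)=g(v)$ and $v'(f)=v'(\I)$ for all our valuations. We choose the reduction modulo $p$ so that these finitely many values are preserved. In characteristic $p$ the map $\tau$ is defined in the same way, its coefficients being the Hasse derivatives.

\emph{Step 3. Counting in characteristic $p$.} For large $q$ consider the subspaces
$$\mathcal{P}_0=H^0(Y,qmL\otimes\I^{[q]})\subset\mathcal{P}=R_{qm}(qg)\subset R_{qm}[t].$$
By \eqref{frob} and Lemma \ref{basic}, the codimension of $\mathcal{P}_0$ is at most
$$q^dc_\I(mL+aA)\leq q^d(1+C/m)\,c_\I(mL)\leq q^d(1+C/m)\,w.$$
With \eqref{asym} this gives
\begin{equation}\label{upper}
\dim\mathcal{P}/\mathcal{P}_0\leq q^d\Delta+o(q^d),
\end{equation}
and in particular $\Delta\geq0$.

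We now construct many elements of $\mathcal{P}/\mathcal{P}_0$. Put
$$m'=m-\lceil m/\ell\rceil-2r,\qquad g_0=g-\tilde g/\ell,\qquad g_1=g-g/\ell,\qquad l=\lceil q/\ell\rceil.$$
Let $\Gamma$ be the set of $\alpha\in\mathbb{N}^d$ with $|\alpha|\leq\kappa q$. It has at least $(\kappa q)^d/d!$ elements. The integer $qm-lm-qr-qm'$ is at least $qr-m$, so the corresponding multiple of $L$ has a section $\zeta$ that does not vanish at the centers of the $v\in\mathcal{S}$. For $u=(u_\alpha)\in R_{m'}(g_1)^{\oplus\Gamma}$ we define
$$\Psi(u)=f^l\,\zeta\,y_0^q\sum_{\alpha\in\Gamma}x^\alpha u_\alpha^q\in R_{qm}[t].$$
The map $\Psi$ is additive and $q$-linear. It takes values in $\mathcal{P}$, because $lg+qg_1\geq qg$. We claim that
\begin{equation}\label{claim}
\Psi(u)\in\mathcal{P}_0\quad\Longrightarrow\quad u_\alpha\in R_{m'}(g_0)\text{ for all }\alpha.
\end{equation}

Fix $v$ with $g(v)>0$ and trivialize $L$ at its center. We may assume that $u\neq0$, and we put $\mu=\min_\alpha v(u_\alpha)$. Consider
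$$\Pi=\tau(f)^l\,\tau(\zeta y_0^q)\sum_{\alpha\in\Gamma}u_\alpha^q\,(x+z)^\alpha.$$
The last factor is a polynomial in $z$ of degree at most $\kappa q$. The minimum of $v$ on its coefficients is $q\mu$, since translation by $x$ is invertible over $\OO_v$. The middle factor is a unit. For large $q$ we have $l\leq(1+\kappa)q/\ell$, and so
\begin{equation}\label{gauss}
v_\theta(\Pi)\leq l\,v'(\I)+q\mu+\kappa q\theta\leq q\,(\mu+\tilde g(v)/\ell).
\end{equation}
Every coefficient of $\Pi$ has valuation at least $q\mu$. So its terms of degree at least $q$ have $v_\theta\geq q(\mu+\theta)$. In degree less than $q$ we have $\tau(h^q)\equiv h^q$ for all $h\in\OO_v$. It follows that in these degrees $\Pi$ agrees with $\tau(\Psi(u))$, and that its coefficients lie in $\I^{[q]}$. So these terms have $v_\theta\geq qg(v)$. Comparing with \eqref{gauss}, we get
$$\min(g(v),\mu+\theta)\leq\mu+\tilde g(v)/\ell.$$
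Since $\tilde g(v)/\ell\leq(1+3\kappa)g(v)/\ell<\theta$, this forces $\mu\geq g_0(v)$, and \eqref{claim} is proved.

By \eqref{claim} we have $\dim\mathcal{P}/\mathcal{P}_0\geq|\Gamma|\,(w_{m'}(g_0)-w_{m'}(g_1))$. Letting $q\to\infty$ in \eqref{upper} gives
\begin{equation}\label{gain}
w_{m'}(g_0)-w_{m'}(g_1)\leq d!\,\kappa^{-d}\Delta.
\end{equation}

We also need a lower bound for $w_{m'}(g_0)$. Apply \eqref{frob} and Lemma \ref{basic}(i) to the ideal defined by the conditions $v\geq g_0(v)$, $v\in\mathcal{S}$. With $l'=\lfloor q(1-2/\ell)\rfloor$ we get, for large $q$,
$$q^dw_{m'}(g_0)\geq w_{q(m'-ar)}(qg_0)\geq w_{l'm}(l'g).$$
Here we used that $g_0\geq(1-2/\ell)g$, and that $m'-ar>(1-2/\ell)m$ because $m/\ell\geq C$. By \eqref{asym},
\begin{equation}\label{lower}
w_{m'}(g_0)\geq(1-2/\ell)^de.
\end{equation}

\emph{Step 4. Conclusion.} The inequalities \eqref{gain} and \eqref{lower} also hold in characteristic zero. We have $g_1\leq(1-\frac1\ell)g_0+\frac1\ell\tilde g$, so by convexity
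$$\overline w_{m'}(g_0)\leq\overline w_{m'}(\tilde g)+\ell\,\big(\overline w_{m'}(g_0)-\overline w_{m'}(g_1)\big).$$
Together with \eqref{gain} and \eqref{lower} this gives
$$(1-2/\ell)^de\leq\overline w_{m'}(\tilde g)+(\ell+1)N_m+d!\,\kappa^{-d}\ell\Delta.$$
Put $h(v)=jv(\J)$. By \eqref{mult} and convexity, $\overline w_{m'}(\tilde g)\leq w_k(h)+4\kappa w$. Since $R_k(h)$ contains $H^0(Y,kL\otimes\J^j)$, the proof is complete.
\end{proof}

\section{The Main Theorems}
In this section we deduce the results of the introduction from the following statement about a neighborhood of one cscK fiber.

\begin{thm}\label{local}
Let $(M_b,L)$, $b\in B$, be a smooth family of polarized manifolds over a complex scheme of finite type, with a fiberwise action of a torus $T$. Suppose that $(M_{b_0},L)$ is cscK and has $T$ as a maximal torus of automorphisms. Then there are a Zariski open neighborhood $B'$ of $b_0$, a number $\varepsilon>0$ and an integer $m_0$ such that
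$$m\,\Chow(W)\geq\varepsilon\|W\|$$
for all $b\in B'$, all $m\geq m_0$ and all reduced $T$-invariant filtrations $W$ of $H^0(M_b,mL)$.
\end{thm}

\begin{proof}
\emph{Step 1. The limit manifold.} We may assume that $B$ is reduced and connected. Then $c_\xi$, $\overline\alpha$ and, for large $m$, $\overline\alpha_m$ do not depend on $b$. Let $\Bbbk\subset\C$ be a countable algebraically closed field over which the family, the action and $b_0$ are defined. Let $B_1,B_2,\dots$ be the Zariski open neighborhoods of $b_0$ that are defined over $\Bbbk$. If the theorem fails, there are points $b_i\in B_1\cap\dots\cap B_i$ and reduced filtrations $W_i$ on $M_i=M_{b_i}$, of level $m_i\geq i$, such that
\begin{equation}\label{bad}
m_i\,\Chow(W_i)<\|W_i\|/i.
\end{equation}
This forces $\|W_i\|>0$.

Fix a nonprincipal ultrafilter on $\mathbb{N}$. The words ``almost all $i$'' and the symbol $\lim_i$ refer to it. The corresponding ultrapower $\KK$ of $\C$ is an algebraically closed field with the cardinality of the continuum. A sequence of complex points of a $\Bbbk$-scheme of finite type defines a $\KK$-point. In particular the $b_i$ define a point $b_\infty\in B(\KK)$, and we call $M_\infty$ the fiber over it.

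Conversely, any finite collection of algebraic data on $M_\infty$ is defined over a finitely generated $\Bbbk$-subalgebra of $\KK$. Representing its generators by sequences, we get a homomorphism from this algebra to $\C$ for almost all $i$. Any given nonzero element has nonzero image for almost all $i$. So the data specialize to $M_i$, and every property that holds over a dense open subset of the spectrum holds for almost all $i$. This applies to models, to intersection numbers and to the data on which uniform constants depend.

Let $\eta$ be the point of the $\Bbbk$-scheme $B$ that lies under $b_\infty$. It belongs to every $B_l$, so $b_0$ is in its closure. The complex points lying over $\eta$ form the complement of countably many proper subvarieties of this closure, so they are dense in it for the classical topology. By Theorem \ref{open}, applied over a resolution of the closure, one of them, say $b'$, has a cscK fiber with maximal torus $T$. The points $b_\infty$ and $b'$ give embeddings of the countable field $\Bbbk(\eta)$ in $\KK$ and in $\C$, and these differ by an isomorphism $\KK\cong\C$. This isomorphism identifies $(M_\infty,L,T)$ with $(M_{b'},L,T)$. The conclusion of Theorem \ref{bj} is purely algebraic, so it holds on $M_\infty$ with some $\sigma>0$.

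\emph{Step 2. Normalization.} Fix an integer $\Theta>2/\sigma$. Translate and scale the weights of $W_i$ so that the smallest one is $0$ and $\|W_i\|=\Theta$. Then replace each weight by its integer part. This lowers $\|W_i\|$ by at most $1/m_i$, and it raises the energy by at most $1/m_i$. It also raises the potential, so \eqref{red} continues to hold.

We still call $W_i$ the resulting normalized filtrations. We write $\vp_i$, $\I_i$, $w_i$, $e_i$, $\Delta_i$ for the objects attached to them in section 3. By \eqref{bad},
\begin{equation}\label{small}
\lim_i\|W_i\|=\Theta,\qquad\lim_im_i\Chow(W_i)\leq1.
\end{equation}
By \eqref{rr} we have $\frac{Vm_i^d}{n!}\Chow(W_i)=\Delta_i+O(m_i^n)$, and $\Delta_i\geq0$ by Proposition \ref{gap}. Hence
\begin{equation}\label{energy}
\lim_iE(\vp_i)=-\Theta,\qquad\Delta_i\leq Cm_i^n\quad\text{for almost all }i.
\end{equation}

\emph{Step 3. The limit potential.} Let $r$ be the integer attached to the trivial model, and fix $k_0\geq r$ such that $(k_0-nr)L-K_{M_i}$ is ample for almost all $i$. For every power of two $k>k_0$ put
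$$\J_{i,k}=\J\big(\I_i^{(k-k_0)/m_i}\big).$$
We use the standard properties of multiplier ideals in \cite[Chapter 9]{La}. By Nadel vanishing and Castelnuovo-Mumford regularity, $kL\otimes\J_{i,k}$ is globally generated on $M_i\times\mathbb{A}^1$. The ideal $\J_{i,k}$ is invariant under $\C^*\times T$ and contains $\I_i$. So it is the flag ideal of a normalized $T$-invariant filtration $W_{i,k}$ of level $k$, whose potential we call $\psi_{i,k}$. Subadditivity gives
$$\J_{i,2k}\subset\J_{i,k}^2,\qquad \I_i\subset\J_{i,k}^{\lfloor m_i/(k-k_0)\rfloor}.$$
Since $k\lfloor m_i/(k-k_0)\rfloor\geq m_i$ when $m_i$ is large, for fixed $k$ and almost all $i$ we have
\begin{equation}\label{order}
\vp_i\leq\psi_{i,2k}\leq\psi_{i,k}.
\end{equation}

We claim that the weights of $W_{i,k}$ are bounded independently of $i$. For a positive integer $\Lambda$, let $\mathfrak a$ be the base ideal of $(W_i)_{\Lambda m_i}$. Suppose that $\mathfrak a$ has multiplicity at least $m_i/k$ at some point. The bundle $m_iL$ separates jets of order $\lfloor m_i/r\rfloor$, so $(W_i)_{\Lambda m_i}$ has codimension at least $(m_i/k)^n/n!$. Then $w_i\geq\Lambda m_i(m_i/k)^n/n!$, and so $\Lambda\leq Ck^n$. For a larger $\Lambda$ the multiplicity is everywhere less than $m_i/k$, and so $\J(\mathfrak a^{k/m_i})$ is trivial. Therefore
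$$t^{\Lambda k}\in\J\big((t^{\Lambda m_i}\mathfrak a)^{k/m_i}\big)\subset\J_{i,k},$$
which proves the claim.

For fixed $k$ the filtrations $W_{i,k}$ are thus points of finitely many flag bundles over $B$. They define a normalized $T$-invariant filtration $W_{\infty,k}$ on $M_\infty$, with potential $\psi_k$. For each $k$ and $\xi$ we have $E(\psi_k)=E(\psi_{i,k})$ and $\psi_k(v_\xi)=\psi_{i,k}(v_\xi)$ for almost all $i$. The inclusions $\J_{i,2k}\subset\J_{i,k}^2$ pass to the limit, so the sequence $\psi_k$ is decreasing. By \eqref{energy} and \eqref{order} we have $E(\psi_k)\geq-\Theta$. Hence $\psi_k$ decreases to a $T$-invariant potential $\vp_\infty\in\E^1$. The following proposition, which we prove at the end of the section, says that no energy is lost.

\begin{prop}\label{compact}
We have $E(\vp_\infty)=-\Theta$.
\end{prop}

\emph{Step 4. The contradiction.} By \eqref{red} and \eqref{order} we have $\psi_k(v_\xi)+\langle\overline\alpha,\xi\rangle-c_\xi\geq0$ for all $k$ and $\xi$. The same then holds for $\vp_\infty$, and so $J_T(\vp_\infty)\geq\Theta$.

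Let $\Y$ be a model for $M_\infty$ and let $\Y_i$ be its specializations. By Proposition \ref{sharp} and \eqref{small} we have $\lim_i\M_{\Y_i}(\vp_i)\leq2$. Lemma \ref{hodge} then gives
$$\M_\Y(\psi_k)=\lim_i\M_{\Y_i}(\psi_{i,k})\leq2+C\,(E(\psi_k)+\Theta)^{1/2},$$
where $C$ depends on $\Y$ and $\Theta$ but not on $k$. Letting $k\to\infty$ and using Proposition \ref{compact}, we get $\M_\Y(\vp_\infty)\leq2$. This holds for every $\Y$, so \eqref{sup} and Step 1 give
$$2<\sigma\Theta\leq\sigma J_T(\vp_\infty)\leq\M(\vp_\infty)\leq2,$$
a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Matsusaka's theorem \cite{Mt} there is $r=r(P)$ such that $kL$ is very ample without higher cohomology for all $k\geq r$. Choose a maximal torus $T\subset\Aut(M,L)$, and embed $M$ in $\PP^{P(r)-1}\times\PP^{P(r+1)-1}$ using bases of eigenvectors. Then $L=\OO(-1,1)|_M$. We obtain a point of a fixed quasi-projective scheme, namely the open subset of the Hilbert scheme where the subscheme is smooth and connected and $\OO(-1,1)$ is ample on it.

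By maximality, $T$ is the identity component of the stabilizer of this point in the diagonal torus of the product of the two projective linear groups. A torus acting on a scheme of finite type has only finitely many stabilizers. So all the triples $(M,L,T)$ occur in finitely many families as in Theorem \ref{local}, parametrized by the fixed loci of these tori. Every subset of a Noetherian space is quasi-compact, so finitely many of the neighborhoods given by Theorem \ref{local} contain all the cscK triples. We get $\varepsilon$ and $m_0$ that depend only on $P$.

Let $m\geq m_0$. If $\Aut(M,L)$ is finite then every filtration is reduced, and $(M,mL)$ is Chow stable. In general, we saw in section 2 that the condition $\overline\alpha_m=\overline\alpha$ is necessary. Assume that it holds, and let $T'$ be the identity component of the preimage of $T$ in $SL(R_m)$. By \eqref{twist}, $T'$ fixes the Chow form.

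A one-parameter subgroup of the centralizer $Z(T')$ gives a $T$-invariant filtration $W$. If $W^\xi$ is a reduced twist, then
$$\Chow(W)=\Chow(W^\xi)\geq\frac{\varepsilon}{m}\|W^\xi\|.$$
This is positive unless the subgroup lies in $T'$. By the Hilbert-Mumford criterion the Chow form is stable for $Z(T')/T'$, and so its $Z(T')$-orbit is closed. Luna's criterion \cite{Lu} says that a vector fixed by a torus has closed orbit if its orbit under the centralizer of that torus is closed. Hence $(M,mL)$ is Chow polystable.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Fano manifolds of dimension $n$ have finitely many Hilbert polynomials \cite{KMM}. The K-polystable ones are K\"ahler-Einstein \cite{CDS}, \cite{Ti}, and the K-stable ones also have finite automorphism group. The manifolds in (b) have a K\"ahler-Einstein metric in $c_1(L)$ by \cite{Au}, \cite{Ya}, and $\Aut(M,L)$ is finite because they are not uniruled.
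\end{proof}

\begin{proof}[Proof of Theorem \ref{moduli}]
Let $b_0$ be a point of the set in (a), and apply Theorem \ref{local} with $T$ trivial. By semicontinuity we can shrink $B'$ so that $\Aut(M_b,L)$ is finite for all $b\in B'$.

Consider a normal ample test configuration for such a fiber. For sufficiently divisible $m$ it induces a filtration $W_m$ of $R_m$, whose potential does not depend on $m$. As $m\to\infty$, $\|W_m\|$ converges to its $J$-functional, and $2m\,\Chow(W_m)$ converges to its Donaldson-Futaki invariant (see \cite{BHJ}). So $(M_b,L)$ is uniformly K-stable, and it is cscK by Theorem \ref{tr}. This proves (a).

For (b), take $m\geq\max(m_0(P),r(P))$ and consider the Hilbert scheme of $\PP^{P(m)-1}$ with polynomial $k\mapsto P(mk)$. The following conditions define an open subscheme: $M$ is smooth and connected, it is embedded by a complete linear system, $\OO_M(1)$ has no higher cohomology, and $c_1(\OO_M(1))$ is divisible by $m$ in $H^2(M,\mathbb{Z})$. Since $\mathrm{Pic}^0(M)$ is divisible, the last condition means that $\OO_M(1)=mL$ for some $L$. By (a), the locus described in (b) is open in this subscheme.

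On this locus the Hilbert-Chow morphism is injective, hence quasi-affine. By Theorem \ref{main} its image consists of stable points. By \cite[Proposition 1.18]{MFK} every point of the locus is stable for the pullback of the Chow line bundle. By \cite[Theorem 1.10]{MFK} the geometric quotient exists and is quasi-projective.
\end{proof}

\begin{proof}[Proof of Proposition \ref{compact}]
We know that $E(\vp_\infty)\geq-\Theta$, and we prove the opposite inequality. Fix $0<\kappa<1/4$, an integer $\beta$ larger than the constant of Proposition \ref{gap}, and a power of two $k$ with $k-k_0\geq4d\beta/\kappa$. For almost all $i$ we can apply Proposition \ref{gap} to $W_i$ with
$$\ell=\lfloor m_i/\beta\rfloor,\qquad c=\frac{k-k_0}{m_i},\qquad j=j_i=\Big\lceil\frac{m_i}{(k-k_0)(1-4\kappa)}\Big\rceil,$$
and in degree $j_ik\geq m_i$. The ideal $\J$ is then $\J_{i,k}$.

The dimension that appears in that proposition is at most the total weight of the filtration induced by $W_{i,k}$ on $R_{jk}$. By Gotzmann's regularity theorem, applied to the flat limit defined by $W_{i,k}$, this total weight is a polynomial in $j$ of degree at most $d$ for $j\geq j_0$, with $j_0$ independent of $i$. The polynomial is determined by finitely many ranks, so for almost all $i$ it is the same as the one for $W_{\infty,k}$. Its leading term is $-E(\psi_k)V(jk)^d/n!$.

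Now divide the inequality of Proposition \ref{gap} by $Vm_i^d/n!$ and take $\lim_i$. By \eqref{small} and \eqref{energy} we get
$$\Theta\leq-\Big(\frac{k}{(k-k_0)(1-4\kappa)}\Big)^dE(\psi_k)+4\kappa\Theta+\frac{C}{\beta\kappa^d},$$
where $C$ does not depend on $k$, $\beta$ or $\kappa$. Letting first $k\to\infty$, then $\beta\to\infty$ and finally $\kappa\to0$, we conclude that $\Theta\leq-E(\vp_\infty)$.
\end{proof}

\end{document}
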